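# The integrality gap of the induced matching LP is $\frac58\Delta+O(1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that finds, in a graph of maximum degree $\Delta$, an induced matching of size at least $\nu_s^*/(\frac58\Delta+6)$. Here $\nu_s^*$ is the value of the standard linear programming relaxation. The coefficient $\frac58$ is best possible. This proves the asymptotic conjecture of Baste, Fürst and Rautenbach, who obtained the coefficient $0.97995$. We also prove that every graph with $m$ edges has an induced matching of size at least $4m/(5\Delta^2)$. For even $\Delta$ this is the sharp bound predicted by the Erdős–Nešetřil conjecture.

## 1. Introduction

Throughout, $G=(V,E)$ is a finite simple graph with $m$ edges and maximum degree at most $\Delta$, where $\Delta\ge1$. A matching is *induced* if no edge of $G$ joins two of its edges. Let $\nu_s(G)$ be the largest size of an induced matching, and let $\nu(G)$ be the matching number.

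For $x\in\mathbb R_{\ge0}^E$, the *load* of a vertex $v$ is $p_v=\sum_{u\in N(v)}x_{uv}$. We call $x$ *feasible* if

$$p_u+p_v-x_{uv}\le 1\qquad\text{for every }uv\in E. \tag{1}$$

In particular, all loads of a feasible vector are at most $1$. The integral feasible vectors are exactly the incidence vectors of induced matchings. Let $\nu_s^*(G)$ be the maximum of $x(E)=\sum_e x_e$ over all feasible $x$.

### Previous results

Lin, Mestre and Vasiliev [9] rounded this linear program with ratio $\Delta$, even with edge weights. They also showed that the weighted integrality gap is at least $\Delta-1$. For the unweighted problem, Baste, Fürst and Rautenbach [1] obtained the ratio $(1-\epsilon)\Delta+\frac12$ with $\epsilon\approx0.02005$, and the ratio $\frac73$ for $\Delta=3$. For regular graphs, Gotthilf and Lewenstein [6] obtained $\frac34\Delta+O(1)$. To my knowledge, these leading coefficients have not been improved.

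For even $\Delta$, let $C_5^\Delta$ be obtained from the $5$-cycle by replacing each vertex with an independent set of size $\Delta/2$. It has $\frac54\Delta^2$ edges, and $\nu_s(C_5^\Delta)=1$. The constant vector $1/(2\Delta-1)$ is feasible, so the integrality gap is at least

$$\frac{5\Delta^2}{8\Delta-4}>\frac58\Delta .$$

Baste, Fürst and Rautenbach conjectured that the gap is at most $\frac58\Delta+O(1)$, and that an efficient algorithm attains this ratio. Their Conjecture 1 also predicts the exact gap, which for even $\Delta$ is the fraction above.

For regular graphs, the question is how small $\nu_s/m$ can be. The Erdős–Nešetřil conjecture (see [4]) says that $E$ can be partitioned into at most $\frac54\Delta^2$ induced matchings. It would imply $m\le\frac54\Delta^2\nu_s$. This consequence was known in special cases, including $\nu_s=1$ [2], bipartite graphs [4], and $\Delta=4$ [7]. The best general bound I know is $m\le(\frac32\Delta^2-\frac12\Delta)\nu_s$, from [6]; see also [5].

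The recent colouring bounds I know of have coefficients above $\frac32$: the coefficient is $1.73$ in [3], and an announced value $1.5924$ is reported in [10]. The strong clique version of the Erdős–Nešetřil conjecture, proved in the recent preprint [8], is a different weakening of it.

### New results

**Theorem 1.** *There is a deterministic polynomial-time algorithm that, given a graph $G$ of maximum degree at most $\Delta$, finds an induced matching $M$ with*
$$\nu_s^*(G)\le\Big(\frac58\Delta+6\Big)|M|.$$

The degree $\Delta$ need not be fixed. Theorem 1 proves both parts of the $\frac58\Delta+O(1)$ conjecture, and $C_5^\Delta$ shows that it is optimal up to the additive constant. It improves the ratios of both [1] and [9] for every $\Delta\ge17$. For comparison, the general ratio of [1] is below $\Delta$ only for $\Delta\ge25$.

**Theorem 2.** *Every graph $G$ with $m$ edges and maximum degree at most $\Delta$ satisfies*
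$$\text{(a)}\quad \nu_s(G)\ge\frac{4m}{5\Delta^2},\qquad\qquad\text{(b)}\quad \nu_s(G)\ge\frac{4\nu(G)}{5\Delta}.$$
*Induced matchings of at least these sizes can be found in polynomial time.*

The graph $C_5^\Delta$ gives equality in (a) for even $\Delta$, and in (b) when $4$ divides $\Delta$. Part (b) improves the bound $\nu_s\ge\nu/(2(1-\epsilon)\Delta+1)$ of [1].

In a $\Delta$-regular graph, summing (1) over all edges gives $\nu_s^*\le m/(2\Delta-1)$. So (a) gives the ratio $5\Delta^2/(8\Delta-4)$ for regular graphs, which for even $\Delta$ is exactly the conjectured value. For general graphs I do not determine the additive term predicted by Conjecture 1 of [1].

### Method

We start from the local search of Gotthilf and Lewenstein [6], which replaces one matching edge by two. We add one-for-one exchanges that reduce the weight of the undominated vertices. Section 2 describes the local optima, using arguments about $2K_2$-free graphs in the spirit of Chung, Gyárfás, Tuza and Trotter [2]. This already proves Theorem 2.

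A local optimum can still be too small compared with $x(E)$, because of vertices with load above $\frac12$. In that case we find a second induced matching whose deletion, together with its neighbours, costs little LP value. We then recurse. This step uses the minimal dominating set argument of Faudree, Gyárfás, Schelp and Tuza [4]. The idea of deleting a cheap part and recursing comes from [1, 9]. All proofs below are self-contained.

**Notation.** We write $z^+=\max\{z,0\}$ and $w(S)=\sum_{s\in S}w_s$. For $S\subseteq V$, let $N(S)=\bigcup_{v\in S}N(v)$; this set may meet $S$. For an induced matching $M$, put
$$G\ominus M=G-N(V(M)).$$
Note that $V(M)\subseteq N(V(M))$. The union of $M$ and any induced matching of $G\ominus M$ is an induced matching of $G$.

## 2. Stable induced matchings

Let $w$ be a strictly positive weight function on $V$. For an induced matching $M$, let $D(M)=V\setminus N(V(M))$. For $e\in M$, let $P_e=G\ominus(M-e)$. Call $M$ *$w$-stable* if the following hold.

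* **(S1)** $D(M)$ is independent.
* **(S2)** For every $e\in M$, the graph $P_e$ has no induced matching of size two.
* **(S3)** For every $e\in M$ and every edge $f$ of $P_e$, we have $w(D(M-e+f))\ge w(D(M))$.

If a condition fails, we can either increase $|M|$, or keep $|M|$ and decrease $w(D(M))$. So a $w$-stable matching exists. If all weights are integer multiples of $1/L$, one can be found in time polynomial in $|V|$ and $L\,w(V)$.

Fix a $w$-stable matching $M$ and write $D=D(M)$. For $e=uv\in M$, let $A_e$, $B_e$ and $C_e$ be the sets of vertices whose neighbourhood in $V(M)$ is exactly $\{u\}$, $\{v\}$ and $\{u,v\}$, respectively. Then $v\in A_e$ and $u\in B_e$. The sets $A_e,B_e,C_e,D$ partition $V(P_e)$. Put
$$I_e=D\cap N(A_e\cup B_e).$$

**Lemma 3.** *Every $e\in M$ is of one of the following types.*

* **Type 1.** *There are partitions $A_e=A^+\cup A^-$ and $B_e=B^+\cup B^-$ such that each of the four parts has weight at least $w(I_e)>0$. Moreover, $A^+$ is completely joined to $B^-$, and $B^+$ is completely joined to $A^-$.*
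* **Type 2.** *There is a set $K_e\subseteq C_e$ with $w(K_e)\ge w(I_e)$ that has no neighbour in $D\setminus I_e$.*

*Proof.* Let $e=uv$, and write $A,B,C$ for $A_e,B_e,C_e$. For a vertex $y$, let $\Gamma(y)=N(y)\cap D$. We use two facts.

**(F1)** *If $a\in A$ and $b\in B$ are nonadjacent, then $\Gamma(a)=\Gamma(b)$.*

Indeed, $a\ne v$ because $v$ is adjacent to $b$. If $z\in\Gamma(a)\setminus\Gamma(b)$, then $\{az,vb\}$ contradicts (S2). The other inclusion is symmetric.

**(F2)** *For an edge $yy'$ of $P_e$, let $U_{yy'}$ be the set of vertices of $A\cup B\cup C$ adjacent to neither $y$ nor $y'$. Then $U_{yy'}\cup\big(D\setminus(\Gamma(y)\cup\Gamma(y'))\big)$ is independent, and*
$$w(U_{yy'})\ge w(\Gamma(y)\cup\Gamma(y')).$$

Indeed, the set claimed to be independent is $D(M-e+yy')$. So the two claims follow from (S2) and (S3).

If $I_e=\emptyset$, then $e$ has type 2 with $K_e=\emptyset$. Otherwise, let $\Gamma_1,\dots,\Gamma_t$ be the distinct inclusion-maximal sets among the $\Gamma(y)$ with $y\in A\cup B$. They are nonempty, and their union is $I_e$. Let
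$$A^i=\{a\in A:\Gamma(a)=\Gamma_i\},\qquad B^i=\{b\in B:\Gamma(b)=\Gamma_i\}.$$
If $a\in A^i$, then $U_{ua}=B\setminus N(a)\subseteq B^i$ by (F1). Hence $w(B^i)\ge w(\Gamma_i)>0$ by (F2). The symmetric statement also holds, and at least one of $A^i,B^i$ is nonempty. Therefore both $A^i$ and $B^i$ have weight at least $w(\Gamma_i)$. Choose $a_i\in A^i$ and $b_i\in B^i$.

*Case $t=1$.* Put $A^+=A^1$, $A^-=A\setminus A^1$, $B^+=B^1$ and $B^-=B\setminus B^1$. The two complete joins follow from (F1).

Take $z\in\Gamma_1=I_e$. The independent set $U_{a_1z}$ contains $v$, so it is disjoint from $B\cup C$. None of its vertices is adjacent to $z$, so $U_{a_1z}\subseteq A^-$. Thus $w(A^-)\ge w(I_e)$ by (F2). Symmetrically, $w(B^-)\ge w(I_e)$. So $e$ has type 1.

*Case $t\ge2$.* Let $i\ne j$, $y\in A^i\cup B^i$ and $y'\in A^j\cup B^j$. Then $y$ and $y'$ are adjacent. Otherwise, choosing $z\in\Gamma_i\setminus\Gamma_j$ and $z'\in\Gamma_j\setminus\Gamma_i$ gives an induced matching $\{yz,y'z'\}$ in $P_e$.

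In particular, $a_ib_{i+1}$ is an edge, with indices taken modulo $t$. Put $U_i=U_{a_ib_{i+1}}$. A vertex of $B$ that is not adjacent to $a_i$ lies in $B^i$ by (F1), and so it is adjacent to $b_{i+1}$. Similarly, a vertex of $A$ that is not adjacent to $b_{i+1}$ is adjacent to $a_i$. Hence $U_i\subseteq C$. By (F2), $w(U_i)\ge w(\Gamma_i)$, and $U_i$ has no neighbour in $D\setminus I_e$.

The sets $U_i$ are pairwise disjoint: if $c\in U_i\cap U_j$ with $i\ne j$, then $\{vc,a_ia_j\}$ contradicts (S2). So $e$ has type 2 with $K_e=\bigcup_iU_i$. ∎

Assign one type to each $e\in M$, and define
$$k(v)=|N(v)\cap V(M)|,\qquad I=\bigcup_{e\in M}I_e,\qquad Z=D\setminus I,\qquad J=N(Z).$$
We will use the following properties.

* **(P1)** $\sum_vk(v)\le2\Delta|M|$, and $k(v)\ge1$ if and only if $v\notin D$.
* **(P2)** $k(v)\ge2$ for $v\in J$, and $k(v)=2$ for $v\in K_e$.
* **(P3)** The set $J$, the sets $A_e\cup B_e$ and the sets $K_e$ are pairwise disjoint subsets of $V\setminus D$.

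To see the first part of (P2), let $v\in J$. By (S1), $k(v)\ne0$. If $k(v)=1$, then $v\in A_e\cup B_e$ for some $e$, so all neighbours of $v$ in $D$ lie in $I$. This contradicts $v\in N(Z)$. Also, $K_e\cap J=\emptyset$ by Lemma 3. The remaining claims are immediate from the definitions.

### Proof of Theorem 2

Suppose that $w(N(S))\ge w(S)$ for every independent set $S$, and let $M$ be $w$-stable. Let $I'$ be the union of the sets $I_e$ over the edges of type 1. By Lemma 3 and (P3), $w(V\setminus D)\ge4w(I')$. Since $I'\subseteq D$, it follows that $w(I')\le\frac15w(V)$. Using $w(J)\ge w(Z)$, we obtain
$$
\begin{aligned}
\sum_{u\in V(M)}w(N(u))=\sum_vk(v)w_v
&\ge w(V\setminus D)+w(J)+\sum_{e\text{ of type 2}}w(K_e)\\
&\ge w(V)-w(I')\ \ge\ \tfrac45w(V).
\end{aligned}
$$

For (a), delete the isolated vertices and let $w_v$ be the degree of $v$. The assumption on $w$ holds because every edge meeting an independent set $S$ has its other end in $N(S)$. We get $2\Delta^2|M|\ge\frac85m$.

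For (b), pass to the subgraph induced by the vertices of a maximum matching, and take $w\equiv1$. The assumption holds because this subgraph has a perfect matching. We get $2\Delta|M|\ge\frac85\nu(G)$.

In both cases the local search takes polynomial time. ∎

## 3. Two tools

The first tool is the argument of [4].

**Lemma 4.** *Let $X$ and $S$ be disjoint independent sets. In polynomial time one can find an induced matching $T$ of edges between $X$ and $S$ such that $W=V(T)\cap X$ satisfies $N(W)\cap S=N(X)\cap S$.*

*Proof.* Take an inclusion-minimal $W\subseteq X$ with $N(W)\cap S=N(X)\cap S$. Each vertex of $W$ has a neighbour in $S$ that is adjacent to no other vertex of $W$. Match it to such a neighbour. ∎

**Lemma 5.** *Let $x$ be feasible and let $0\le t\le1$. If $p_u\ge1-t$, then*
$$\sum_{y\in N(u)}(p_y-t)^+\le1-t.$$

*Proof.* Put $\delta=p_u+t-1\ge0$. By (1), $p_y-t\le x_{uy}-\delta$ for every $y\in N(u)$. So the sum of $p_y-t$ over any nonempty set of neighbours of $u$ is at most $p_u-\delta=1-t$. ∎

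## 4. The main inequality

Put $\gamma=\frac58\Delta+5$.

**Proposition 6.** *Let $x$ be a rational feasible vector such that*

* **(R1)** *the set $H=\{v:p_v>\frac12\}$ is independent, and*
* **(R2)** *$p_u+p_v\le\frac{11}8$ for every edge $uv$.*

*In polynomial time one can find induced matchings $M^*$ and $T$ such that, with $F=E\setminus E(G\ominus T)$,*
$$4x(E)+x(F)\le4\gamma|M^*|+\gamma|T|. \tag{2}$$

The proof occupies this section. For a non-isolated vertex $v$, let $\alpha_v$ denote the largest load of a neighbour of $v$.

### Step 1. Distributing $2x(E)$ with at most $\frac58$ on each vertex

Call a vertex $h$ a *donor* if $p_h>\frac58$, and call the neighbours of donors *receivers*. By (R1), receivers have load at most $\frac12$. In particular, $x_{hl}\le\frac12$ for every edge $hl$ at a donor $h$.

For each donor $h$, define numbers $\theta_{hl}$, for $l\in N(h)$, with sum $1$ as follows.

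* If $x_{hl}\le p_h/2$ for all $l$, put $\theta_{hl}=x_{hl}/p_h$.
* Otherwise there is a unique $l_0$ with $x_{hl_0}>p_h/2$. Put $\theta_{hl_0}=\frac12$, and put $\theta_{hl}=x_{hl}/(2p_h-2x_{hl_0})$ for $l\ne l_0$.

Both denominators lie in $[2p_h-1,\,1]$. In the second case we also have $x_{hl_0}\le\frac12<x_{hl_0}/p_h$. So in all cases
$$x_{hl}\le\theta_{hl}\le\min\Big\{\frac12,\ \frac{x_{hl}}{2p_h-1}\Big\}.$$
Put $s_{hl}=(p_h-\frac58)\theta_{hl}$, and let $r(a)=(a-\frac58)/(2a-1)$. The function $r$ is increasing on $[\frac58,1]$, with $r(1)=\frac38$. We have
$$\Big(p_h-\frac58\Big)x_{hl}\le s_{hl}\le\min\Big\{\frac12\Big(p_h-\frac58\Big),\ r(p_h)\,x_{hl}\Big\}. \tag{3}$$

Each edge $uv$ now puts a charge $\xi(u,v)$ on $u$ and a charge $\xi(v,u)$ on $v$. If neither end is a donor, both charges equal $x_{uv}$. For an edge $hl$ at a donor $h$, put
$$\xi(h,l)=x_{hl}-s_{hl},\qquad \xi(l,h)=x_{hl}+s_{hl}.$$
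The two charges of an edge $uv$ are nonnegative and sum to $2x_{uv}$. Let $q_v=\sum_{y\in N(v)}\xi(v,y)$. Then $q(V)=2x(E)$.

By (3), every receiver $l$ satisfies
$$q_l\le(1+r(\alpha_l))\,p_l. \tag{4}$$
Moreover,
$$\xi(v,y)\le\Big(\frac{13}8-p_v\Big)x_{vy}\qquad\text{for }v\in H,\ y\in N(v). \tag{5}$$
For donors this follows from (3). The other vertices of $H$ have $\xi(v,y)=x_{vy}$ and $p_v\le\frac58$.

**Claim A.** *Every vertex $v$ has $q_v\le\frac58$.*

*Proof.* If $v$ is not a receiver, then $q_v=\min\{p_v,\frac58\}$. Let $l$ be a receiver, and put $b=p_l\le\frac12$. If $b\le\frac38$, then (4) gives $q_l\le\frac{11}8\cdot\frac38<\frac58$.

Suppose that $b>\frac38$, and let $j$ be the number of donors adjacent to $l$. If $j=1$, then (3) and (R2) give $q_l-b\le\frac12(\frac34-b)$. If $j\ge2$, then (3) and (1) give $s_{hl}\le\frac12(x_{hl}+\frac38-b)$ for each of these donors $h$. Therefore
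$$q_l-b\le\tfrac12\big(b+j(\tfrac38-b)\big)\le\tfrac12(\tfrac34-b).$$
In both cases $q_l\le\frac38+\frac b2\le\frac58$. ∎

### Step 2. Weights for the local search

Define the *surplus* of $v$ as $\sigma_v=\frac58-q_v\ge0$. Put
$$w_v=\begin{cases}\min\{q_v,\,2\sigma_v\}&\text{if $v$ is a receiver,}\\ q_v&\text{otherwise.}\end{cases}$$

**Claim B.** *If $Y$ and $Y'$ are disjoint nonempty vertex sets that are completely joined, then*
$$\sigma(Y)+\sigma(Y')\ge\tfrac12\min\{w(Y),w(Y')\}-\tfrac78 .$$

*Proof.* For $t\in[\frac5{12},\frac58]$, put $\rho(t)=\frac5{8t}-1\in[0,\frac12]$. Every vertex $v$ satisfies
$$\sigma_v\ge\rho(t)w_v-\tfrac32(p_v-t)^+. \tag{6}$$
For a receiver this holds because $\sigma_v\ge w_v/2$. For any other vertex, $w_v=q_v\le p_v$ and $\sigma_v-\rho(t)w_v=\frac5{8t}(t-q_v)$, where $\frac5{8t}\le\frac32$.

Let $u$ be a vertex of largest load $a$ in $Y\cup Y'$. We may assume that $u\in Y$. If $a\le\frac12$, the claim follows by summing (6) with $t=\frac12$, since $\rho(\frac12)=\frac14$.

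Otherwise let $t=\max\{1-a,\frac5{12}\}$. We have $Y'\subseteq N(u)$ and $p_u\ge1-t$. So (6) and Lemma 5 give
$$\sigma(Y')\ge\rho(t)w(Y')-\tfrac32(1-t)\ge\rho(t)w(Y')-\tfrac78 .$$
If $t=\frac5{12}$, then $\rho(t)=\frac12$ and we are done. If not, then $t=1-a$ and $\frac12<a<\frac7{12}$. Applying (6) with $a$ in place of $t$ gives $\sigma(Y)\ge\rho(a)w(Y)$. The claim follows because
$$\rho(a)+\rho(1-a)=\frac5{8a(1-a)}-2\ge\frac12 .\qquad ∎$$

Let $L=100\Delta$ and $\hat w_v=(\lfloor Lw_v\rfloor+1)/L$. Then $\hat w_v>0$ and $w_v<\hat w_v\le w_v+1/L$. Compute a $\hat w$-stable matching $M$. This takes polynomial time, since we may assume that $\Delta\le|V|$. We use the notation of Section 2 for $M$ and $\hat w$.

### Step 3. The charge outside $Z\cup J$

Each of the sets $A^\pm$, $B^\pm$, $K_e$ in Lemma 3 has at most $\Delta$ vertices, and has $\hat w$-weight at least $\hat w(I_e)\ge w(I_e)$. So its $w$-weight is at least $w(I_e)-0.01$.

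If $e$ has type 1, apply Claim B to the pairs $(A^+,B^-)$ and $(B^+,A^-)$. This gives
$$\sum_{v\in A_e\cup B_e}\big(\tfrac58k(v)-q_v\big)=\sigma(A_e\cup B_e)\ge w(I_e)-1.76 .$$
If $e$ has type 2, then (P2) and Claim A give
$$\sum_{v\in K_e}\big(\tfrac58k(v)-q_v\big)\ge\tfrac58|K_e|\ge w(K_e)\ge w(I_e)-0.01 .$$
By Claim A, $\frac58k(v)-q_v\ge0$ for every $v\notin D$. Using (P3), we conclude that
$$\sum_{v\notin D\cup J}\big(\tfrac58k(v)-q_v\big)\ge w(I)-1.76|M| .$$
For $l\in I$, put $\lambda_l=q_l-w_l\ge0$. Since $D$ is the disjoint union of $I$ and $Z$, we obtain
$$q\big(V\setminus(Z\cup J)\big)\le\frac58\sum_{v\notin J}k(v)+1.76|M|+\lambda(I). \tag{7}$$

### Step 4. The charge on $Z\cup J$, and the matching $T$

Apply Lemma 4 to the disjoint independent sets $H\cap J$ and $Z$. Let $T$ be the resulting matching, and put $Q=N(V(T)\cap H\cap J)$. Then:

* $|Q|\le\Delta|T|$;
* every vertex of $Q$ has load at most $\frac12$, by (R1);
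* every vertex of $Z$ with a neighbour in $H$ belongs to $Q$.

Every edge of $F$ meets $N(V(T))\subseteq Q\cup J$, and every edge that meets $Z$ also meets $J$. Therefore
$$x(F)\le p(J)+\tfrac12|Q\setminus Z|. \tag{8}$$

For $v\in J$, put
$$\beta_v=\sum_{l\in N(v)\cap Z}\tfrac52x_{vl}+\sum_{y\in N(v)\setminus Z}\big(\xi(v,y)+\tfrac12x_{vy}\big).$$
All edges at $Z$ go to $J$, so
$$\beta(J)=q(Z\cup J)+\tfrac12p(J). \tag{9}$$

If $v\in J\setminus H$, then $\beta_v\le\frac52p_v\le\frac54$.

Now let $v\in J\cap H$. Since $p_v(\frac{17}8-p_v)\le(\frac{17}{16})^2<\frac54$, inequality (5) gives $\xi(v,y)+\frac12x_{vy}\le\frac5{4p_v}x_{vy}$. Hence
$$\beta_v\le\frac54+\sum_{l\in N(v)\cap Z}\Big(\frac52-\frac5{4p_v}\Big)x_{vl}.$$
Every $l$ in this sum lies in $Q\cap Z$ and has $\alpha_l\ge p_v>\frac12$. Summing over $v\in J$ gives
$$\beta(J)\le\frac54|J|+\sum_{l\in Q\cap Z}\Big(\frac52-\frac5{4\alpha_l}\Big)p_l\le\frac54|J|+\frac5{16}|Q\cap Z|+\lambda(Z),$$
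where we define
$$\lambda_l=\left(\Big(\frac52-\frac5{4\alpha_l}\Big)p_l-\frac5{16}\right)^+\ \text{ for }l\in Q\cap Z,\qquad \lambda_l=0\ \text{ for }l\in Z\setminus Q.$$
Combining this with (8), (9), (P2) and $|Q|\le\Delta|T|$, we obtain
$$q(Z\cup J)+\frac12x(F)\le\frac58\sum_{v\in J}k(v)+\frac5{16}\Delta|T|+\lambda(Z). \tag{10}$$

Adding (7) and (10), and using (P1), gives
$$2x(E)+\frac12x(F)\le\Big(\frac54\Delta+1.76\Big)|M|+\frac5{16}\Delta|T|+\lambda(D). \tag{11}$$

### Step 5. The error term $\lambda(D)$

For $0\le t\le\frac12$, let
$$H_t=\{v:p_v>1-t\},\qquad S_t=D\cap N(H_t),\qquad \Phi(t)=\sum_{l\in S_t}(p_l-t)^+ .$$
The sets $H_t$ and $S_t$ are disjoint and independent, by (R1) and (S1). Lemma 4 gives an induced matching $T_t$ such that every vertex of $S_t$ has a neighbour in $V(T_t)\cap H_t$. Applying Lemma 5 to each vertex of $V(T_t)\cap H_t$ gives
$$\Phi(t)\le(1-t)|T_t|. \tag{12}$$

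Suppose that $l\in D$ is not a receiver. Then $\lambda_l=0$. For $l\in I$ this is because $w_l=q_l$. For $l\in Q\cap Z$ it is because $\alpha_l\le\frac58$ and $p_l\le\frac12$.

For a receiver $l\in I$, inequality (4) gives
$$\lambda_l=\big(3q_l-\tfrac54\big)^+\le\big(3(1+r(\alpha_l))p_l-\tfrac54\big)^+ .$$
We have $r(\frac{13}{20})=\frac1{12}$, $r(\frac7{10})=\frac3{16}$ and $r(1)=\frac38$. Each of the products $\frac{13}4\cdot\frac38$, $\frac{57}{16}\cdot\frac7{20}$ and $\frac{33}8\cdot\frac3{10}$ is less than $\frac54$. This gives the first three rows of the following table. The last two rows follow directly from the definition of $\lambda_l$ in Step 4.

| Receiver $l$ lies in | Range of $\alpha_l$ | Upper bound on $\lambda_l$ | $l$ belongs to |
|---|---|---|---|
| $I$ | $(\frac58,\frac{13}{20}]$ | $\frac{13}4(p_l-\frac38)^+$ | $S_{3/8}$ |
| $I$ | $(\frac{13}{20},\frac7{10}]$ | $\frac{57}{16}(p_l-\frac7{20})^+$ | $S_{7/20}$ |
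| $I$ | $(\frac7{10},1]$ | $\frac{33}8(p_l-\frac3{10})^+$ | $S_{3/10}$ |
| $Z$ | $(\frac58,\frac34]$ | $\frac56(p_l-\frac38)^+$ | $S_{3/8}$ |
| $Z$ | $(\frac34,1]$ | $\frac54(p_l-\frac14)^+$ | $S_{1/4}$ |

Let $M^*$ be a largest matching among $M$, $T_{3/8}$, $T_{7/20}$, $T_{3/10}$ and $T_{1/4}$. The rows of the table concern disjoint sets of vertices. In particular, the first and fourth rows together contribute at most $\frac{13}4\Phi(\frac38)$. By (12),
$$
\begin{aligned}
\lambda(D)&\le\tfrac{13}4\Phi(\tfrac38)+\tfrac{57}{16}\Phi(\tfrac7{20})+\tfrac{33}8\Phi(\tfrac3{10})+\tfrac54\Phi(\tfrac14)\\
&\le\Big(\tfrac{13}4\cdot\tfrac58+\tfrac{57}{16}\cdot\tfrac{13}{20}+\tfrac{33}8\cdot\tfrac7{10}+\tfrac54\cdot\tfrac34\Big)|M^*|
=\tfrac{523}{64}|M^*|\le8.18|M^*| .
\end{aligned}
$$
Since $1.76+8.18<10$, inequality (11) yields
$$2x(E)+\tfrac12x(F)\le\big(\tfrac54\Delta+10\big)|M^*|+\tfrac5{16}\Delta|T| .$$
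Multiplying by $2$ and using $\frac58\Delta\le\gamma$ gives (2). Every construction above takes polynomial time. This proves Proposition 6. ∎

## 5. Proof of Theorem 1

### Vectors satisfying (R1)

Let $x$ be a rational feasible vector satisfying (R1). We find an induced matching $M$ with $x(E)\le\gamma|M|$ by recursion on $|V|$. Restricting $x$ to an induced subgraph preserves both feasibility and (R1), so the recursive calls below are valid. If $E=\emptyset$, return the empty matching.

*Case 1: some edge $uv$ has $p_u+p_v>\frac{11}8$.* By (1), the edges meeting $\{u,v\}$ have total value at most $1$. For each $y\in N(u)\setminus\{v\}$, the edges at $y$ other than $uy$ have total value $p_y-x_{uy}\le1-p_u$. The same holds with $u$ and $v$ exchanged. So the edges that are not in $G\ominus\{uv\}$ have total value at most
$$1+(\Delta-1)(2-p_u-p_v)\le1+\tfrac58(\Delta-1)\le\gamma .$$
Return $uv$ together with the matching found recursively in $G\ominus\{uv\}$.

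*Case 2: (R2) holds.* Compute $M^*$ and $T$ by Proposition 6. If $T=\emptyset$, then (2) gives $x(E)\le\gamma|M^*|$, and we return $M^*$.

Otherwise, recursively find an induced matching $M'$ of $G\ominus T$ with $x(E)-x(F)\le\gamma|M'|$. Adding this inequality to (2) gives
$$5x(E)\le4\gamma|M^*|+\gamma|T\cup M'| .$$
Return the larger of the induced matchings $M^*$ and $T\cup M'$.

Each call makes at most one recursive call, on a smaller graph and with a restriction of the same vector. So the running time is polynomial.

### The general case

Compute a rational optimal solution $x$ of the linear program. Let $H_0=\{v:p_v>\frac12\}$, and let $M_0$ be an inclusion-maximal induced matching of $G[H_0]$. By maximality, the set $R=H_0\cap N(V(M_0))$ meets every edge of $G[H_0]$. Define
$$x'_e=x_e\prod_{v\in e\cap R}\frac1{2p_v}.$$
Then $0\le x'\le x$, so $x'$ is feasible. Every vertex of $R$ has load at most $\frac12$ under $x'$, so $x'$ satisfies (R1).

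Apply Lemma 5 with $t=\frac12$ to each of the $2|M_0|$ vertices of $V(M_0)$. This gives
$$x(E)-x'(E)\le\sum_{v\in R}p_v\Big(1-\frac1{2p_v}\Big)=\sum_{v\in R}\Big(p_v-\frac12\Big)\le|M_0| .$$
The recursive algorithm above finds an induced matching $M_1$ with $x'(E)\le\gamma|M_1|$. Let $M$ be the larger of $M_0$ and $M_1$. Then
$$\nu_s^*(G)=x(E)\le\gamma|M_1|+|M_0|\le\Big(\frac58\Delta+6\Big)|M| .\qquad ∎$$

## References

[1] J. Baste, M. Fürst, D. Rautenbach, Linear programming based approximation for unweighted induced matchings — breaking the $\Delta$ barrier, arXiv:1812.05930.

[2] F. R. K. Chung, A. Gyárfás, Zs. Tuza, W. T. Trotter, The maximum number of edges in $2K_2$-free graphs of bounded degree, *Discrete Math.* 81 (1990), 129–135.

[3] E. Davey, E. Hurley, R. de Joannis de Verclos, R. J. Kang, J. Volec, Strong edge-colouring via local flag algebras, arXiv:2607.17421.

[4] R. J. Faudree, A. Gyárfás, R. H. Schelp, Zs. Tuza, Induced matchings in bipartite graphs, *Discrete Math.* 78 (1989), 83–87.

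[5] M. Fürst, M. Leichter, D. Rautenbach, Locally searching for large induced matchings, *Theoret. Comput. Sci.* 720 (2018), 64–72.

[6] Z. Gotthilf, M. Lewenstein, Tighter approximations for maximum induced matchings in regular graphs, *Lecture Notes in Comput. Sci.* 3879 (2006), 270–281.

[7] F. Joos, V. H. Nguyen, Induced matchings in graphs of degree at most 4, *SIAM J. Discrete Math.* 30 (2016), 154–165.

[8] Z. Lu, C. Qiao, Q. Ying, H. Song, The proof of the Faudree–Gyárfás–Schelp–Tuza conjecture, arXiv:2611.38638.

[9] M. C. Lin, J. Mestre, S. Vasiliev, Approximating weighted induced matchings, *Discrete Appl. Math.* 243 (2018), 304–310.

[10] X. Lu, Y.-D. Feng, Strong edge-colouring of graphs with forbidden induced stars, arXiv:2612.09037.
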